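\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ran}{\operatorname{ran}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\stp}{\operatorname{stp}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\rest}{\mathbin{\restriction}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Pow}{\mathcal{P}}
\newcommand{\So}{S^\kappa_\omega}
\newcommand{\EP}{E^{\mathcal{P}}_{\omega\text{-club}}}
\newcommand{\Etwo}{E^{2}_{\omega\text{-club}}}
\newcommand{\Ekap}{E^{\kappa}_{\omega\text{-club}}}
\newcommand{\iso}[1]{{\cong_{#1}}}
\newcommand{\PI}{\mathbf{I}}
\newcommand{\PII}{\mathbf{II}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{claim}[definition]{Claim}
\newtheorem{corollary}[definition]{Corollary}
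\newtheorem{question}[definition]{Question}

\title{The Borel-reducibility Main Gap in Every Generalized Baire Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the following in ZFC, for every uncountable cardinal $\kappa$ with $\kappa^{<\kappa}=\kappa$. If $T$ is a classifiable theory and $T'$ is a non-classifiable theory, then the isomorphism of models of $T$ of size $\kappa$ is continuously reducible to that of $T'$, and there is no Borel reduction in the other direction. This settles a conjecture of Friedman, Hyttinen and Kulikov, which was known for successor cardinals under additional assumptions on cardinal arithmetic. We also show that $(\Pow(\kappa),\subseteq)$ embeds into the $\Delta^1_1$ equivalence relations strictly between the two isomorphism relations.
\end{abstract}

\section{Introduction}

In this paper $\kappa$ is an uncountable cardinal with $\kappa^{<\kappa}=\kappa$. This is the standing assumption of the subject, and we make no other. It implies that $\kappa$ is regular and that $\kappa\geq2^\omega$. The spaces $\kappa^\kappa$ and $2^\kappa$ carry the bounded topology, in which a basic open set consists of the extensions of a fixed sequence of length less than $\kappa$. The \emph{Borel} sets are generated from the basic open sets by unions and intersections of at most $\kappa$ sets. A function is Borel if the preimages of open sets are Borel. For equivalence relations $E$ and $E'$ we write $E\leq_B E'$ if some Borel function $f$ satisfies $x\mathrel{E}y\Leftrightarrow f(x)\mathrel{E'}f(y)$, and $E\leq_c E'$ if some continuous function does.

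Theories are complete and first order, in a countable relational vocabulary. A theory is \emph{classifiable} if it is superstable and has neither DOP nor OTOP.

\begin{definition}
Fix a bijection $\pi\colon\kappa^{<\omega}\to\kappa$. Given a vocabulary $\{P_m\mid m<\omega\}$ and $\eta\in2^\kappa$, let $\A_\eta$ be the structure on $\kappa$ in which $P_m(\bar a)$ holds if and only if $\eta(\pi(m,\bar a))=1$. For a theory $T$, put $\eta\cong_T\xi$ if $\A_\eta$ and $\A_\xi$ are isomorphic models of $T$, or if neither of them is a model of $T$.
\end{definition}

Let $\So$ be the set of ordinals below $\kappa$ of cofinality $\omega$. We will compare isomorphism relations with the following versions of equivalence modulo the non-stationary ideal.

\begin{definition}
Let $\X=\prod_{\delta<\kappa}\Pow(\delta)$, with the bounded topology. For $x,y\in\X$, put $x\mathrel{\EP}y$ if $\{\delta\in\So\mid x(\delta)\neq y(\delta)\}$ is non-stationary. The same condition defines $\Etwo$ on $2^\kappa$ and $\Ekap$ on $\kappa^\kappa$.
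\end{definition}

Note that $\X$ is homeomorphic to $2^\kappa$ and that $\Etwo\leq_c\EP$.

Friedman, Hyttinen and Kulikov \cite{FHK} conjectured that $\iso{T}\leq_B\iso{T'}$ whenever $T$ is classifiable and $T'$ is not. Hyttinen, Kulikov and Moreno \cite{HKM} studied the stronger property
\[
H(\kappa):\quad\text{if $T$ is classifiable and $T'$ is not, then }\iso{T}\leq_c\iso{T'}\text{ and }\iso{T'}\nleq_B\iso{T}.
\]
For $\kappa=\lambda^+$ with $\lambda^{<\lambda}=\lambda$ and $2^\lambda>2^\omega$, they showed that $H(\kappa)$ holds in $L$ and that it can be forced. They asked whether the strict reduction is provable in ZFC, and how far the assumptions on $\kappa$ can be weakened. The best answer so far is due to Moreno.

\begin{thm*}[{\cite[Theorem A]{Mo23}}]
If $\kappa=\lambda^+=2^\lambda$ and $2^{2^\omega}\leq\lambda=\lambda^{\omega_1}$, then $H(\kappa)$ holds.
\end{thm*}

This leaves out $\aleph_1$, $\aleph_2$, the successors of singular cardinals of cofinality $\omega$ or $\omega_1$, and all limit cardinals. For strongly inaccessible $\kappa$ the reduction is known if $T'$ is stable with OCP \cite{HM} or superstable with S-DOP \cite{Mo22}. Feldman and Moreno \cite{FM} recently obtained a continuous reduction for such $\kappa$ when $T$ has fewer than $\kappa$ models of size $\kappa$ and $T'$ is unstable or superstable non-classifiable. We remove all of these restrictions.

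\begin{thm*}
$H(\kappa)$ holds for every uncountable $\kappa=\kappa^{<\kappa}$. More precisely, if $T$ is classifiable and $T'$ is not, then
\[
\iso{T}\leq_c\EP\leq_c\iso{T'}\quad\text{and}\quad\EP\nleq_B\iso{T}.
\]
\end{thm*}

In particular $\Etwo\leq_c\iso{T'}$ for every non-classifiable $T'$. This answers \cite[Question 4.9]{MR}, including the DOP case left open in \cite{Mo23}. We also show in ZFC that $(\Pow(\kappa),\subseteq)$ embeds between $\iso{T}$ and $\iso{T'}$, which was obtained by forcing in \cite{HKM}.

The proofs in \cite{HKM,Mo23} use a diamond sequence to compress the information about a model of $T$ into one bit at each $\delta<\kappa$. We keep a whole subset of $\delta$ and code it by a set of ladders on $\delta$. These sets of ladders are constructed in Section~\ref{sec:ladders}, and they are turned into models in Section~\ref{sec:nonclass}.

\section{Reduction to $\EP$}

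Shelah \cite[Chapter XIII]{Sh90} proved that the models of a classifiable theory of size $\kappa>2^\omega$ are determined by their $L_{\infty\kappa}$-theories. We need this for $\kappa=2^\omega$ too. It is a consequence of the decomposition theorem of Shelah and Buechler \cite{SB}, as noted in \cite[Theorem 0.4]{Sh25}, and we include the derivation.

We work in $T^{eq}$ and follow \cite[Definition 2.2]{HHL}. For $N\prec M$, write $N\subseteq_{na}M$ if every formula over $N$ with a solution in $M\setminus N$ has, for each finite $Z\subseteq N$, a solution in $N\setminus\acl(Z)$. A \emph{tree decomposition} in $M$ is a family of countable models $M_t\subseteq_{na}M$, indexed by a tree of finite sequences, with the following properties.
\begin{itemize}
\item If $s$ is an immediate successor of $t$, then $M_t\subseteq_{na}M_s$ and $\tp(M_s/M_t)$ has weight one. If $t$ has an immediate predecessor $t^-$, this type is orthogonal to $M_{t^-}$.
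\item The models at the immediate successors of $t$ are independent over $M_t$.
\end{itemize}

\begin{theorem}[{\cite[Theorems A and C]{SB}, \cite[Theorem 2.3]{HHL}}]\label{thm:SB}
Let $T$ be classifiable and $M\models T$.
\begin{enumerate}
\item If $N$ is a proper elementary submodel of $M$, then some element of $M\setminus N$ has a regular type over $N$.
\item A tree decomposition in $M$ is an independent tree of models. If it is maximal, then $M$ is prime and minimal over its union.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:class}
If $T$ is classifiable, then $L_{\infty\kappa}$-equivalent models of $T$ of size $\kappa$ are isomorphic.
\end{lemma}

\begin{proof}
Let $M$ and $M'$ be such models. Any sequence of length less than $\kappa$ in one of them can be \emph{moved} to the other, that is, matched with a sequence so that the two expansions are $L_{\infty\kappa}$-equivalent. We build maximal tree decompositions $\{M_t\}$ and $\{M'_t\}$ on the same tree, and isomorphisms $f_t\colon M_t\to M'_t$ that increase along branches and preserve $L_{\infty\kappa}$-types. To begin, take a countable $M_\emptyset\subseteq_{na}M$ and move it to $M'$.

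Suppose that $f_t$ is given, and identify $M_t$ with $M'_t$ through $f_t$. A \emph{candidate} is a countable $N\subseteq_{na}M$ that satisfies the first condition above in the role of $M_s$. Let $P$ be the set of elements that lie in a candidate and have a regular type over $M_t$. Define $P'\subseteq M'$ in the same way. Moving over $M_t$ preserves these notions. Every candidate meets $P$ by Theorem~\ref{thm:SB}(1). Having weight one, a candidate is dominated over $M_t$ by each of its elements in $P$.

Fix a non-orthogonality class of regular types over $M_t$. Forking over $M_t$ is a pregeometry on the elements whose types are in this class. Well-order the $L_{\infty\kappa}$-types over $M_t$ of those elements of $P$, and let $Q_i\subseteq P$ and $Q'_i\subseteq P'$ be the sets of realizations of the $i$-th type. Choose a basis $X_i$ of $Q_i$ over $\bigcup_{j<i}Q_j$, and a basis $X'_i$ of $Q'_i$ over $\bigcup_{j<i}Q'_j$.

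If $|X_i|<\kappa$, move $X_i$ over $M_t$ to a set $Y\subseteq Q'_i$. Dependence is witnessed by finite tuples, which can be moved back and forth over $M_tX_i$ and $M_tY$. So $Y$ is a basis of $Q_i'$ over $\bigcup_{j<i}Q'_j$, and $|X'_i|=|X_i|$. By symmetry, and since the models have size $\kappa$, we have $|X_i|=|X'_i|$ in all cases.

Taking unions over all $i$ and all classes, we get maximal $M_t$-independent sets $X\subseteq P$ and $X'\subseteq P'$, and a bijection $c\mapsto c'$ between them that preserves $L_{\infty\kappa}$-types over $M_t$. For $c\in X$ choose a candidate containing $c$, and move it over $M_tc$ to a candidate containing $c'$. These are the models at the immediate successors of $t$. They are independent by domination. No further candidate is independent from them, because every candidate meets $P$ (or $P'$).

Both decompositions are therefore maximal. The map $\bigcup_tf_t$ is elementary, since the trees are independent and types over models are stationary. By Theorem~\ref{thm:SB}(2) it extends to an elementary embedding of $M$ into $M'$, which is onto by minimality.
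\end{proof}

Write $\eta\equiv\xi$ if $\A_\eta$ and $\A_\xi$ are $L_{\infty\kappa}$-equivalent. The next lemma is the argument of Hyttinen and Moreno \cite[Theorem 2.8]{HM}, with a bound on the number of values at each coordinate.

\begin{lemma}\label{lem:EF}
There is a continuous map $\eta\mapsto x_\eta$ from $2^\kappa$ to $\X$ with the following properties. For every $\eta$ we have $x_\eta(\delta)\neq\emptyset$ on a club. If $\eta\equiv\xi$, then $x_\eta(\delta)=x_\xi(\delta)$ on a club. If $\eta\not\equiv\xi$, then $x_\eta(\delta)\neq x_\xi(\delta)$ on a club.
\end{lemma}

\begin{proof}
Enumerate $\kappa^{<\kappa}$ as $\{\bar a_\alpha\mid\alpha<\kappa\}$. For $\rho\in\kappa^{<\omega}$, let $g_\eta(\rho)<\kappa$ code the lengths of the sequences $\bar a_{\rho(i)}$ and the atomic type of their concatenation in $\A_\eta$. There are only $\kappa$ possibilities to code.

For $\delta\leq\kappa$ and $g,g'\colon\delta^{<\omega}\to\delta$, consider the following game of length $\omega$. In round $n$, player $\PI$ chooses one of the ordinals $\rho(n),\rho'(n)<\delta$ and $\PII$ chooses the other. Player $\PII$ wins if $g(\rho\rest n)=g'(\rho'\rest n)$ for all $n$. Write $g\approx_\delta g'$ if she has a winning strategy. This is an equivalence relation, as strategies can be composed. By the Ehrenfeucht--Fra\"iss\'e theorem for $L_{\infty\kappa}$, we have $\eta\equiv\xi$ if and only if $g_\eta\approx_\kappa g_\xi$.

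For infinite $\delta<\kappa$ there are at most $2^{|\delta|}$ classes of $\approx_\delta$. Label them by distinct non-empty subsets of $\delta$. If $\delta$ is infinite and closed under $g_\eta$, let $x_\eta(\delta)$ be the label of $g_\eta\rest\delta^{<\omega}$. Otherwise let $x_\eta(\delta)=\emptyset$. This value depends on a bounded part of $\eta$, so the map is continuous.

The game for $g_\eta$ and $g_\xi$ is closed, so one of the players has a winning strategy. That player also wins the restricted game at every $\delta$ closed under the strategy, $g_\eta$ and $g_\xi$.
\end{proof}

\begin{corollary}\label{cor:class}
If $T$ is classifiable, then $\iso{T}\leq_c\EP$ and every $\iso{T}$-class is Borel.
\end{corollary}

\begin{proof}
Replace $x_\eta(\delta)$ by $\emptyset$ whenever $\A_\eta\rest\delta\not\models T$. Since $\A_\eta\rest\delta\prec\A_\eta$ on a club, Lemmas~\ref{lem:class} and~\ref{lem:EF} show that this gives a continuous reduction.

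A structure of size $\kappa$ has only $\kappa$ sequences of length less than $\kappa$, so its Scott analysis in $L_{\infty\kappa}$ stops before $\kappa^+$. Hence it has a Scott sentence in $L_{\kappa^+\kappa}$, whose models are exactly the structures $L_{\infty\kappa}$-equivalent to it \cite{Ch}. Sentences of $L_{\kappa^+\kappa}$ define Borel sets. Thus every $\equiv$-class is Borel, and so is the set of codes of non-models of $T$. Now apply Lemma~\ref{lem:class}.
\end{proof}

\section{Ladders}\label{sec:ladders}

A \emph{ladder} on $\delta\in\So$ is a strictly increasing cofinal map $\nu\colon\omega\to\delta$. For $\gamma<\delta$ let $\#(\nu,\gamma)$ be the number of $n$ with $\nu(n)<\gamma$. For $F\colon\kappa^{<\omega}\to[\kappa]^{\leq\omega}$ let $F[\nu]=\bigcup_{n<\omega}F(\nu\rest n)$.

\begin{definition}
A set $B$ of ladders on $\delta$ \emph{$F$-covers} a ladder $\nu$ on $\delta$ if there are $\nu_1,\dots,\nu_k\in B$ and $K<\omega$ such that
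\begin{itemize}
\item[(C1)] $\ran\nu_j\subseteq F[\nu]$ for every $j$, and
\item[(C2)] $m\leq K+2\sum_{j=1}^k\#(\nu_j,\nu(m))$ for every $m<\omega$.
\end{itemize}
\end{definition}

Note that (C2) implies $k\geq1$, and that covering is preserved when the values of $F$ are enlarged. The following lemma takes the place of diamond.

\begin{lemma}\label{lem:ladders}
There are sets $B_\delta(c)$ of ladders on $\delta$, for $\delta\in\So$ and $c\subseteq\delta$, with the following property. For every $F\colon\kappa^{<\omega}\to[\kappa]^{\leq\omega}$ and every club $C\subseteq\kappa$ there is a club $C'$ such that, if $\delta\in C'\cap\So$ and $c,c'\subseteq\delta$ are distinct, then one of the sets $B_\delta(c)$, $B_\delta(c')$ contains a ladder with range in $C$ that is not $F$-covered by the other.
\end{lemma}

For $\kappa=2^\omega$ we violate (C2), by comparing rates of growth. For $\kappa>2^\omega$ we violate (C1), by a diagonalization in the style of Shelah's black box \cite{ShBB}.

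\begin{proof}[Proof for $\kappa=2^\omega$]
For each $\delta\in\So$ fix a ladder $\langle\delta_m\mid m<\omega\rangle$ on $\delta$. Since $2^{|\delta|}\leq\kappa=2^\omega$, we can also fix an injection $r_\delta$ of $\Pow(\delta)$ into the positive reals. Let $B_\delta(c)$ consist of the ladders $\nu$ on $\delta$ such that
\[
\#(\nu,\delta_m)\leq m^{r_\delta(c)}\quad\text{for all }m<\omega.
\]
Given $C$, let $C'$ be the set of limits of limit points of $C$. Let $\delta\in C'\cap\So$, and suppose that $r=r_\delta(c)>r_\delta(c')=r'$. The set $Z$ of those $m\geq1$ for which $C\cap[\delta_{m-1},\delta_m)$ is infinite is itself infinite. By choosing finitely many points of $C$ in each of these intervals, and no other points, we get a ladder $\nu$ with $\#(\nu,\delta_m)=\lfloor m^r\rfloor$ for all $m\in Z$. Then $\nu\in B_\delta(c)$.

Suppose that (C2) holds for $\nu_1,\dots,\nu_k\in B_\delta(c')$. For $m\in Z$ we have $\nu(\lfloor m^r\rfloor-1)<\delta_m$, and so $\lfloor m^r\rfloor-1\leq K+2km^{r'}$. This fails for large $m$.
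\end{proof}

\begin{proof}[Proof for $\kappa>2^\omega$]
For $\delta\in\So$ put $\chi_\delta=|\delta|^{\omega}$. A \emph{supply} at $\delta$ is a set of $\chi_\delta$ pairs $(\nu,a)$, where $\nu$ is a ladder on $\delta$ and $\ran\nu\subseteq a\in[\delta]^{\omega}$, such that
\begin{itemize}
\item[(S1)] $a\cap a'$ is bounded in $\delta$ for any two distinct members $(\nu,a)$ and $(\nu',a')$, and
\item[(S2)] $\nu(0)$ takes $|\delta|$ different values as $(\nu,a)$ ranges over the members.
\end{itemize}
Given a function $h\colon\delta^{<\omega}\to\kappa\times[\kappa]^{\leq\omega}$, written $h(\rho)=(\gamma_\rho,a_\rho)$, let
\[
\mathcal F(h)=\Big\{\Big(\langle\gamma_{\rho\rest(n+1)}\mid n<\omega\rangle,\ \bigcup_{n<\omega}a_{\rho\rest n}\Big)\ \Big|\ \rho\in\delta^\omega,\ \sup\ran\rho=\delta\Big\}.
\]
The first step is a form of the $\Delta$-system lemma for trees of Rubin and Shelah \cite{RS}. We prove it with a game like the one used by Veli\v ckovi\'c \cite{Ve}.

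\begin{claim}\label{cl:supply}
For all $F$ and $C$ there is $h\colon\kappa^{<\omega}\to\kappa\times[\kappa]^{\leq\omega}$ such that, for all $\delta\in\So$ in some club, $\mathcal F(h\rest\delta^{<\omega})$ is a supply at $\delta$ whose members satisfy $\ran\nu\subseteq C$ and $F[\nu]\subseteq a$.
\end{claim}

\begin{proof}
Put $\gamma_0=0$ and consider the following game. Player $\PII$ first plays an ordinal $0<\beta_0<\kappa$. In round $n\geq1$, player $\PI$ plays $\alpha_n<\kappa$, and $\PII$ answers with $\gamma_n\in C$ and $\beta_n<\kappa$ such that $\max(\alpha_n,\beta_{n-1})<\gamma_n<\beta_n$. She wins if
\[
F(\gamma_1,\dots,\gamma_n)\subseteq\bigcup_{k\leq n}[\gamma_k,\beta_k)\quad\text{for all }n<\omega.
\]
The game is closed, hence determined. Fix a strategy for $\PI$. As $\kappa>\omega_1$, there are $\gamma_1<\gamma_2<\cdots$ in $C$, of cofinality $\omega_1$, that are closed under this strategy and under $F$. The set $a=\bigcup_nF(\gamma_1,\dots,\gamma_n)$ is countable. So for each $k<\omega$ we can choose $\beta_k$ with $\gamma_k<\beta_k<\gamma_{k+1}$ and $a\cap\gamma_{k+1}\subseteq\beta_k$. These moves are legal against the strategy, and they defeat it because $F(\gamma_1,\dots,\gamma_n)\subseteq\gamma_{n+1}$. Hence $\PII$ has a winning strategy.

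List $\kappa^{<\omega}$ in order type $\kappa$ so that each sequence comes after its proper initial segments. By recursion along the list we attach to each $\rho$ a position in which $\PII$ has followed her strategy, and we call her last move $(\gamma_\rho,\beta_\rho)$. To $\emptyset$ we attach her opening move. For $\rho=\rho'{}^\frown\langle\alpha\rangle$ we continue the position of $\rho'$ by letting $\PI$ play above $\alpha$ and above all the ordinals $\beta_{\rho''}$ defined so far. The intervals $[\gamma_\rho,\beta_\rho)$ are then pairwise disjoint. Put $h(\rho)=(\gamma_\rho,a_\rho)$, where
\[
a_\rho=\{\gamma_\rho\}\cup F(\gamma_{\rho\rest1},\gamma_{\rho\rest2},\dots,\gamma_\rho)\subseteq\bigcup_{k\leq|\rho|}[\gamma_{\rho\rest k},\beta_{\rho\rest k}).
\]

Let $\delta\in\So$ be closed under $\rho\mapsto\beta_\rho$. There are $\chi_\delta$ sequences $\rho\in\delta^\omega$ with supremum $\delta$. Each of them gives a pair $(\nu,a)$ in which $\nu$ is a ladder on $\delta$, $\ran\nu\subseteq C$ and $\ran\nu\cup F[\nu]\subseteq a\subseteq\delta$. The sets $a$ of two different sequences meet only inside the finitely many intervals attached to their common initial segments. This gives (S1). The ordinals $\gamma_{\langle\alpha\rangle}$, $\alpha<\delta$, are distinct, which gives (S2).
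\end{proof}

Next we guess $h$, by the counting argument of Gregory \cite{Gr}. Let $\langle h_\alpha\mid\alpha<\kappa\rangle$ enumerate all functions $\beta^{<\omega}\to\kappa\times[\kappa]^{\leq\omega}$ with $\beta<\kappa$. Let $\mathcal S_\delta$ be the set of supplies at $\delta$ of the form $\mathcal F(h')$, where $h'$ has domain $\delta^{<\omega}$ and is a union of countably many $h_\alpha$ with $\alpha<\delta$. Then $|\mathcal S_\delta|\leq\chi_\delta$. For any $h$ there are club many $\delta$ such that each $h\rest\beta^{<\omega}$, $\beta<\delta$, has an index below $\delta$. So, for all $\delta\in\So$ in some club, the supply given by Claim~\ref{cl:supply} belongs to $\mathcal S_\delta$.

For $\delta<2^\omega$ put $B_\delta(c)=\emptyset$. For $\delta\geq2^\omega$, list $\mathcal S_\delta\times\delta$ as $\langle(\mathcal F_i,\alpha_i)\mid i<i^*\rangle$ with $i^*\leq\chi_\delta$. We choose $(\nu_i,a_i)\in\mathcal F_i$ recursively so that for all $j<i$,
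\[
\ran\nu_j\nsubseteq a_i\quad\text{and}\quad\ran\nu_i\nsubseteq a_j .
\]
By (S1), the first requirement excludes at most one member of $\mathcal F_i$ for each $j$, so fewer than $\chi_\delta$ in total. It suffices to see that $\chi_\delta$ members meet the second requirement. If $\chi_\delta>2^\omega$, this holds because each $a_j$ includes the ranges of at most $2^\omega$ ladders, and distinct members have distinct ladders. If $\chi_\delta=2^\omega$, then $|\delta|=2^\omega>|\bigcup_{j<i}a_j|$. By (S2) there are then $\chi_\delta$ members with $\nu(0)\notin\bigcup_{j<i}a_j$.

Put $B_\delta(c)=\{\nu_i\mid\alpha_i\in c\}$. Given $F$ and $C$, let $\delta\geq2^\omega$ be such that the supply $\mathcal F$ of Claim~\ref{cl:supply} is in $\mathcal S_\delta$. If $c\neq c'$, we may assume that there is $\alpha\in c\setminus c'$. Take $i$ with $(\mathcal F_i,\alpha_i)=(\mathcal F,\alpha)$. Then $\nu_i\in B_\delta(c)$ and $\ran\nu_i\subseteq C$. Every ladder in $B_\delta(c')$ is some $\nu_j$ with $j\neq i$, so its range is not included in $a_i\supseteq F[\nu_i]$. Thus (C1) fails.
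\end{proof}

From now on the sets $B_\delta(c)$ are fixed.

\section{Non-classifiable Theories}\label{sec:nonclass}

We use Ehrenfeucht--Mostowski models. Their vocabulary has to be countable, since $\kappa$ may be $2^\omega$. For DOP the usual construction has a vocabulary of size $2^\omega$, so we give a different one. It rests on the standard analysis of DOP in \cite[X, \S2]{Sh90} and \cite{HaM}.

\begin{lemma}\label{lem:order}
Let $T'$ be superstable with OTOP or DOP. One can assign to each $M\models T'$ a binary relation $R^M$ on finite tuples so that the following hold.
\begin{enumerate}
\item Every elementary embedding $M\to N$ maps $R^M$ into $R^N$.
\item For every linear order $J^*$, some model of $T'$ has an expansion in a countable vocabulary, with Skolem functions and an indiscernible sequence $\langle v_u\mid u\in J^*\rangle$ of finite tuples, with the following property. Let $J\subseteq J^*$ be such that each of its elements has uncountably many elements of $J$ above it, and let $N(J)\models T'$ be the Skolem hull of $\{v_u\mid u\in J\}$. Then $R^{N(J)}(v_u,v_w)\Leftrightarrow u<w$ for all $u,w\in J$.
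\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu=\beth_{(2^\omega)^+}$. We use the following consequence of the Erd\H os--Rado theorem \cite[Lemma 7.2.12]{TZ}. Given a sequence $\langle v_s\mid s<\mu\rangle$ in a structure with a countable vocabulary, there is an indiscernible sequence of order type $J^*$, in a model of the same theory, such that each of its finite increasing subsequences has the type of an increasing subsequence of the given one. We call this \emph{extraction}. It follows that any finite tuple from the Skolem hull of the new sequence can be copied into the original structure, keeping its type and the order of the indices involved.

Suppose first that $T'$ has OTOP. Then there are a type $q(z,x,y)$, a model $M$ and tuples $v_s$, $s<\mu$, such that $q(z,v_s,v_t)$ is realized in $M$ if and only if $s<t$. Let $R^N(x,y)$ say that $q(z,x,y)$ is realized in $N$. Expand $M$ by functions that choose the realizations and by Skolem functions, and extract. For $u<w$ the new functions realize $q(z,v_u,v_w)$ in $N(J)$. For $u\geq w$ a realization could be copied into $M$, which is impossible.

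Now suppose that $T'$ has DOP. By an a-model we mean an $\mathbf F^a_{\aleph_0}$-saturated model. By \cite[X.2.2]{Sh90} there are a-models $M_0\subseteq M_1,M_2$ with $M_1\downarrow_{M_0}M_2$, an a-prime model $M_3$ over $M_1M_2$, and a non-algebraic $p\in S(M_3)$ orthogonal to $M_1$ and to $M_2$. Choose a finite $c\in M_3$ such that $p$ does not fork over $c$ and $p_c=p\rest c$ is stationary. For $z$ of the same type as $c$, let $p_z$ be the conjugate of $p_c$. As $M_3$ is a-atomic over $M_1M_2$, there are finite $a\in M_1$ and $b\in M_2$ with $\stp(c/ab)\vdash\tp(c/M_1M_2)$. Choose a finite $e\in M_0$ with $ab\downarrow_eM_0$, and add $e$ to both $a$ and $b$. Then $b\downarrow_eM_1$.

\begin{claim}\label{cl:dop}
Suppose that $e\subseteq D$, $Da\subseteq U$, $Db\subseteq V$, $D\downarrow_eab$ and $U\downarrow_DV$. Then every Morley sequence of $p_c$ over $abc$ is a Morley sequence over $UVc$.
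\end{claim}

\begin{proof}
We first show that $c\downarrow_{ab}UV$. By superstability we may assume for this that $D$, $U$ and $V$ are finite. It is enough to move $UV$ into $M_1M_2$ by an automorphism over $\acl^{eq}(ab)$, for then $\stp(c/ab)$ has only one extension over $UV$. We do this in three steps.

A realization of $\stp(D/e)$ in $M_0$ is independent from $ab$ over $e$, as is $D$. So we may assume that $D\subseteq M_0$. A realization of $\stp(U/Da)$ in $M_1$ is independent from $b$ over $Da$, as is $U$. So we may assume that $U\subseteq M_1$. Finally, take a finite $D_1$ with $D\subseteq D_1\subseteq M_0$ and $U\downarrow_{D_1}M_0$, so that $U\downarrow_{D_1}M_2$. Let $V'\subseteq M_2$ realize $\stp(V/Db)$ with $V'\downarrow_{Db}D_1$. Then $V'$ is independent from $U$ over $Db$, as is $V$. So we may assume that $V\subseteq M_2$.

From $c\downarrow_{ab}UV$ and the hypotheses we get
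\[
D\downarrow_eabc,\qquad U\downarrow_{Da}bc,\qquad V\downarrow_{Db}Uc .
\]
The type $p_c$ is orthogonal to $a$ and to $b$. Since $c\downarrow_aD$ and $c\downarrow_bD$, it is orthogonal to $Da$ and to $Db$. Hence it is orthogonal to $\stp(D/abc)$, to $\stp(U/Dabc)$ and to $\stp(V/Ubc)$. So a Morley sequence over $abc$ remains one when we add first $D$, then $U$ and then $V$.
\end{proof}

For tuples $a'b'$ and $a''b''$ of the same shape as $ab$, let $R^N(a'b',a''b'')$ say that there is $z\in N$ such that $\tp(a'b''z)=\tp(abc)$ and $N$ contains an uncountable Morley sequence of $p_z$ over $z$. This satisfies (1).

Let $Z=\{a_s,b_s\mid s<\mu\}$ be independent over $e$, where $a_s$ realizes $\stp(a/e)$ and $b_s$ realizes $\stp(b/e)$. Put $v_s=a_sb_s$. For $s<t$ let $W_{st}$ consist of a tuple $c_{st}$ with $\tp(a_sb_tc_{st})=\tp(abc)$ and a Morley sequence $\langle d_{str}\mid r<\mu\rangle$ of $p_{c_{st}}$ over $c_{st}$. Choose these sets so that each $W_{st}$ is independent over $a_sb_t$ from $Z$ and all the others. Let $X$ be the union of $Z$ and all the $W_{st}$, and let $M$ be a-prime over $X$. Clearly $R^M(v_s,v_t)$ holds for $s<t$.

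Let $s\geq t$. Let $D$ consist of $Z\setminus\{a_s,b_t\}$ and the sets $W_{s't'}$ with $s'\neq s$ and $t'\neq t$. Put
\[
U=D\cup a_s\cup\bigcup_{t'>s}W_{st'},\qquad V=D\cup b_t\cup\bigcup_{s'<t}W_{s't}.
\]
There is no set $W_{st}$, so the construction gives $X=U\cup V$, $D\downarrow_ea_sb_t$ and $U\downarrow_DV$. Suppose that $z\in M$, $\tp(a_sb_tz)=\tp(abc)$, and $M$ contains an uncountable Morley sequence of $p_z$. After finitely many terms are deleted, it is a Morley sequence over $a_sb_tz$. By Claim~\ref{cl:dop}, conjugated to $a_sb_tz$, it is then an uncountable indiscernible set over $X$. An a-prime model over $X$ contains no such set \cite[IV.4.18]{Sh90}. Hence $R^M(v_s,v_t)$ fails. In particular the $v_s$ are distinct.

Expand $M$ by the following functions:
\begin{itemize}
\item functions sending $(v_s,v_t)$ to $c_{st}$ and $(v_s,v_t,v_r)$ to $d_{str}$, for $s<t<r$;
\item functions $H_n$, $n<\omega$, such that $\{H_n(z)\mid n<\omega\}$ is a maximal Morley sequence of $p_z$ in $M$ whenever $\tp(z)=\tp(c)$ and $M$ contains no uncountable one;
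\item Skolem functions.
\end{itemize}
Now extract. If $u<w$ in $J$, then the first functions, applied to $v_u$, $v_w$ and the uncountably many $v_r$ with $r>w$, witness $R^{N(J)}(v_u,v_w)$. Suppose that $u\geq w$ and that $z$ witnesses $R^{N(J)}(v_u,v_w)$. Some term $d$ of the uncountable Morley sequence realizes the non-forking extension of $p_z$ to $z\cup\{H_n(z)\mid n<\omega\}$. Copying $v_u,v_w,z,d$ into $M$ contradicts the choice of the functions $H_n$.
\end{proof}

We next pass to ordered trees, which let us treat all non-classifiable theories together. The successors of a node will be indexed by an ordered group.

\begin{definition}
Let $G=\bigoplus_{\alpha<\kappa}\mathbb Ze_\alpha$, where an element is positive if its non-zero coefficient of largest index is positive. For $\gamma<\kappa$ let $G_\gamma$ be the subgroup generated by $\{e_\alpha\mid\alpha<\gamma\}$. A \emph{tree} is a set $I$ with $G^{<\omega}\subseteq I\subseteq G^{\leq\omega}$.

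Finite tuples $\bar s$ and $\bar t$ from $G^{\leq\omega}$ of the same length are \emph{similar}, $\bar s\sim\bar t$, if the following holds for all $i,j$. The longest common initial segment of $s_i,s_j$ has the same length as that of $t_i,t_j$, and the two pairs are in the same lexicographic order.
\end{definition}

Each $G_\gamma$ is convex in $G$, and every tree has size $\kappa$. The case $i=j$ shows that similar tuples have members of the same lengths. There are countably many similarity classes.

For unsuperstable theories, which include the unstable ones, we rely on the following theorem of Shelah.

\begin{theorem}[{\cite[VII.3.6]{Sh90}, \cite[Lemma 1.11]{ShNS}}]\label{thm:tree}
If $T'$ is unsuperstable, then there are formulas $\varphi_n$, a model of $T'$ with a Skolemized expansion in a countable vocabulary, and finite tuples $a_s$, $s\in G^{\leq\omega}$, in this model, such that:
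\begin{enumerate}
\item if $\bar s\sim\bar t$, then $a_{s_1}\dots a_{s_k}$ and $a_{t_1}\dots a_{t_k}$ have the same type in the expansion;
\item for $s\in G^\omega$ and $t\in G^n$, the formula $\varphi_n(a_s,a_t)$ holds if and only if $t=s\rest n$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:EM}
Let $T'$ be non-classifiable. There are a model $M^*\models T'$, tuples $a_s\in M^*$ for $s\in G^{\leq\omega}$, models $M(I)\prec M^*$ of size $\kappa$ for all trees $I$, and countably many \emph{terms}, each a function from a similarity class of non-empty tuples to the finite tuples of $M^*$. There are also relations $R^M_n$ on the finite tuples of each $M\models T'$, preserved by isomorphisms. They satisfy the following for every tree $I$.
\begin{itemize}
\item[(a)] The finite tuples of $M(I)$ are exactly the values $\tau(\bar s)$, with $\tau$ a term and $\bar s$ from $I$. They include $a_s$ for $s\in I$.
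\item[(b)] If $\bar s_1\dots\bar s_k\sim\bar t_1\dots\bar t_k$, then $\tau_1(\bar s_1)\dots\tau_k(\bar s_k)$ and $\tau_1(\bar t_1)\dots\tau_k(\bar t_k)$ have the same type.
\item[(c)] If $\bar s\bar t\sim\bar s'\bar t'$ are from $I$, then $R_n^{M(I)}(\tau(\bar s),\sigma(\bar t))\Leftrightarrow R_n^{M(I)}(\tau(\bar s'),\sigma(\bar t'))$.
\item[(d)] For $s\in I\cap G^\omega$ and $t\in G^n$, we have $R^{M(I)}_n(a_s,a_t)\Leftrightarrow t=s\rest n$.
\end{itemize}
\end{lemma}

\begin{proof}
If $T'$ is unsuperstable, apply Theorem~\ref{thm:tree}. Let $M(I)$ be the Skolem hull of $\{a_s\mid s\in I\}$, let the terms be given by tuples of Skolem terms, and let $R_n$ be defined by $\varphi_n$.

Otherwise $T'$ is superstable with OTOP or DOP. For $s\in I$ let $s^-=s^\frown\langle-\infty\rangle$ and $s^+=s^\frown\langle+\infty\rangle$. Let $L(I)$ consist of these sequences, ordered lexicographically, followed by two more points $o<o'$. Let $J(I)$ be the lexicographic order on the sequences in $L(I)^\omega$ that are eventually equal to $o$. Orders of this kind appear in \cite{HT}. Identify $l\in L(I)$ with $\langle l,o,o,\dots\rangle$.

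For $u\in J(I)$, $l\neq o$ and large $m$, the extensions of $(u\rest m)^\frown\langle l\rangle$ form a copy of $J(I)$. This copy lies above $u$ if $l=o'$ and below $u$ if $l<o$, and it approaches $u$ as $m$ grows. So every open interval and every ray of $J(I)$ contains a copy of $J(I)$. Consequently every finite order-preserving partial map of $J(I)$ extends to an order embedding of $J(I)$ into itself.

Apply Lemma~\ref{lem:order} with $J^*=J(G^{\leq\omega})$. Put $M(I)=N(J(I))$ and $a_s=(v_{s^-},v_{s^+})$. A term sends $\bar s$ to a fixed tuple of Skolem terms evaluated at $v_{u_1},\dots,v_{u_k}$, where each $u_i$ is a fixed finite word in the letters $s_j^-,s_j^+,o,o'$, continued by $o$. The similarity class of $\bar s$ determines the order type of $(u_1,\dots,u_k)$. This gives (a) and (b).

Let $R_n((x,x'),(y,y'))$ mean $R(y,x)\wedge R(x,y')$. Then (d) holds, because $t^-<s^-<t^+$ if and only if $t$ is an initial segment of $s$. In (c), the finite map between the indices involved extends to an embedding of $J(I)$ into itself. This induces an elementary embedding of $M(I)$ into itself, which gives one implication by Lemma~\ref{lem:order}(1). The other implication is symmetric.

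In both cases $|M(I)|\leq\kappa$. The tuples $a_t$, $t\in G^1$, are distinct by (d) for the tree $G^{\leq\omega}$, so $|M(I)|=\kappa$.
\end{proof}

Fix a non-classifiable $T'$ and the objects given by Lemma~\ref{lem:EM}. We now attach a tree $I_x$ to each $x\in\X$. As in the coloured trees of Hyttinen and Kulikov \cite{HK} and their ordered versions \cite{Mo22b,Mo23}, the tree has to contain all bounded modifications of $x$. Here they are produced by translations of $G$, which preserve the order automatically.

Regard $\X$ as an abelian group under coordinatewise symmetric difference. Only $\kappa$ of its elements are eventually $\emptyset$. Enumerate them, with repetitions, as $\langle b_\alpha\mid\alpha<\kappa\rangle$, so that $b_\alpha(\delta)=\emptyset$ for $\delta\geq\alpha$. Let $\ell\colon G\to\X$ be the homomorphism with $\ell(e_\alpha)=b_\alpha$. Then $\ell(z)(\delta)$ depends only on the coset $z+G_\delta$.

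\begin{definition}
A sequence $s\in G^\omega$ is \emph{admissible} if there is a ladder $\nu$ on some $\delta\in\So$ such that $s(2n)=e_{\nu(n)}$ for all $n$, and the coset $s(2n+1)+G_\delta$ is eventually constant. We call $\nu$ the \emph{ladder} of $s$, and the eventual value of $\ell(s(2n+1))(\delta)$ the \emph{shift} of $s$.

For $x\in\X$, the tree $I_x$ consists of $G^{<\omega}$ and the admissible sequences whose ladder $\nu$ on $\delta$ and shift $c$ satisfy $\nu\in B_\delta(x(\delta)\mathbin{\triangle}c)$.
\end{definition}

\begin{lemma}\label{lem:iso}
If $x\mathrel{\EP}y$, then $M(I_x)\cong M(I_y)$.
\end{lemma}

\begin{proof}
Let $d=x\mathbin{\triangle}y$. For $\varepsilon<\kappa$ choose $g(\varepsilon)<\kappa$ so that $b_{g(\varepsilon)}$ agrees with $d$ below $\varepsilon$ and is $\emptyset$ from $\varepsilon$ on. Let $C$ be a club of ordinals closed under $g$ such that $d(\delta)=\emptyset$ for $\delta\in C\cap\So$. For $\gamma<\kappa$ let $w_\gamma=e_{g(\varepsilon)}$, where $\varepsilon$ is the least element of $C$ above $\gamma$.

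Define $h\colon G^{\leq\omega}\to G^{\leq\omega}$ as follows. Whenever $s(2n)=e_\gamma$ and $s(2n+1)$ is defined, add $w_\gamma$ to $s(2n+1)$. Leave all other entries unchanged. Then $h$ is a bijection, and it acts on the immediate successors of each node by a translation of $G$. Hence $h\bar s\sim\bar s$ for every $\bar s$.

Let $\nu$ be a ladder on $\delta$. We check that the coset $w_{\nu(n)}+G_\delta$ is eventually constant, and that eventually $\ell(w_{\nu(n)})(\delta)=d(\delta)$. If $C\cap\delta$ is unbounded in $\delta$, then $\delta\in C$. In this case $w_{\nu(n)}\in G_\delta$ for all $n$, and $d(\delta)=\emptyset$. Otherwise $w_{\nu(n)}=e_{g(\varepsilon)}$ for all large $n$, where $\varepsilon=\min(C\setminus\delta)$. If $\delta<\varepsilon$, then $b_{g(\varepsilon)}(\delta)=d(\delta)$ by the choice of $g$. If $\delta=\varepsilon$, both sides are $\emptyset$.

So $s$ is admissible if and only if $h(s)$ is. In that case they have the same ladder, on $\delta$ say, and their shifts differ by $x(\delta)\mathbin{\triangle}y(\delta)$. Therefore $h[I_x]=I_y$. By Lemma~\ref{lem:EM}(a,b), the map $\tau(\bar s)\mapsto\tau(h\bar s)$ is an isomorphism from $M(I_x)$ onto $M(I_y)$.
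\end{proof}

The converse comes from a quantitative form of Shelah's splitting argument for unsuperstable theories \cite{Sh87}.

\begin{lemma}\label{lem:cover}
Suppose that $M(I_x)\cong M(I_y)$. Then there are $F\colon\kappa^{<\omega}\to[\kappa]^{\leq\omega}$ and a club $C$ such that, for all $\delta\in\So$, every ladder in $B_\delta(x(\delta))$ with range in $C$ is $F$-covered by $B_\delta(y(\delta))$.
\end{lemma}

\begin{proof}
Let $f\colon M(I_x)\to M(I_y)$ be an isomorphism. For $\rho\in\kappa^{\leq\omega}$ put
\[
\hat\rho=\langle e_{\rho(0)},0,e_{\rho(1)},0,\dots\rangle .
\]
For finite $\rho$, write $f(a_{\hat\rho})=\sigma_\rho(\bar t_\rho)$ with $\bar t_\rho$ from $I_y$. Let $F(\rho)$ be the countable set of those $\alpha$ for which $e_\alpha$ is an entry of a member of $\bar t_\rho$.

Identify the terms with natural numbers. Let $\langle N_\gamma\mid\gamma<\kappa\rangle$ be a continuous increasing chain of elementary submodels of $H_\theta$, for a large regular $\theta$. We require that $|N_\gamma|<\kappa$, that $\gamma\subseteq N_\gamma$, and that $N_0$ contains $\kappa$, $G$ and the map $\rho\mapsto(\sigma_\rho,\bar t_\rho)$. Let $C$ be the club of limit ordinals $\gamma$ with $N_\gamma\cap\kappa=\gamma$. For $\gamma\in C$ we have $G_\gamma^{<\omega}\subseteq N_\gamma$ and $N_\gamma\cap G^{\leq\omega}\subseteq G_\gamma^{\leq\omega}$.

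Let $\nu\in B_\delta(x(\delta))$ have range in $C$. Then $\hat\nu\in I_x$, so $f(a_{\hat\nu})=\tau(\bar s)$ for some term $\tau$ and some $\bar s$ from $I_y$. Say that a member $s$ of $\bar s$ is \emph{active at $n$} if there is $k<\omega$ such that
\begin{itemize}
\item $s\rest k\in G_{\nu(n)}^{<\omega}$ and $s(k)\in G_{\nu(n+1)}\setminus G_{\nu(n)}$, and
\item $s\rest k$ is an initial segment of a member of $\bar t_{\nu\rest(n+1)}$.
\end{itemize}

\begin{claim}\label{cl:active}
For all but finitely many $n$, some member of $\bar s$ is active at $n$.
\end{claim}

\begin{proof}
Let $n$ be so large that the members of $\bar s$ that lie in $N_\delta$ lie in $N_{\nu(n)}$. Suppose that no member is active at $n$. Put $\rho=\nu\rest(n+1)$ and $\bar t=\bar t_\rho$, and note that $\bar t\in N_{\nu(n+1)}$. For each $s$ in $\bar s$ we define an initial segment $s^*\in N_{\nu(n)}$.
\begin{itemize}
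\item[(i)] If $s\in N_{\nu(n)}$, let $s^*=s$.
\end{itemize}
Otherwise $s\notin N_\delta$, so $s$ is not a member of $\bar t$ or an initial segment of one. As $\bar t$ is finite, there is a least $m$ such that $s\rest(m+1)$ is not an initial segment of a member of $\bar t$.
\begin{itemize}
\item[(ii)] If $s\rest(m+1)\in G_{\nu(n)}^{<\omega}$, let $s^*=s\rest(m+1)$.
\item[(iii)] If not, let $s^*=s\rest k$, where $k\leq m$ is least with $s(k)\notin G_{\nu(n)}$. Since $s$ is not active at $n$, we have $s(k)\notin G_{\nu(n+1)}$.
\end{itemize}

Consider the statement that there is $\alpha<\kappa$ such that $\rho'=(\nu\rest n)^\frown\langle\alpha\rangle$ satisfies $\sigma_{\rho'}=\sigma_\rho$ and $\bar s^*\bar t_{\rho'}\sim\bar s^*\bar t$. It is true, as witnessed by $\nu(n)$. It can be expressed with parameters in $N_{\nu(n)}$, since a term and a similarity class are described by natural numbers. So it has a witness $\alpha<\nu(n)$. Fix one, and put $\bar t'=\bar t_{\rho'}\in N_{\nu(n)}$.

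We claim that $\bar s\bar t'\sim\bar s\bar t$. It suffices to compare the pairs $(s,t_j)$ and $(s,t'_j)$ for $s$ in $\bar s$. Case (i) is immediate. In case (ii), neither $t_j$ nor $t'_j$ extends $s^*$, so they are related to $s$ as they are to $s^*$. In case (iii), if $t_j$ does not properly extend $s^*$, then neither does $t_j'$, and again their relation to $s^*$ determines their relation to $s$. If both properly extend $s^*$, then $t_j(k)$ and $t'_j(k)$ lie in the convex set $G_{\nu(n+1)}$, which does not contain $s(k)$. So both split from $s$ at $k$, and on the same side.

By Lemma~\ref{lem:EM}(d), $R_{2n+2}^{M(I_x)}$ holds of $(a_{\hat\nu},a_{\hat\rho})$ and fails of $(a_{\hat\nu},a_{\hat\rho'})$. Applying $f$, we see that $R_{2n+2}^{M(I_y)}$ holds of $(\tau(\bar s),\sigma_\rho(\bar t))$ and fails of $(\tau(\bar s),\sigma_\rho(\bar t'))$. This contradicts Lemma~\ref{lem:EM}(c).
\end{proof}

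Let $s_1,\dots,s_r$ be the members of $\bar s$ that are active at infinitely many $n$, and fix $j\leq r$. The witnesses $k$ for $s_j$ increase strictly with $n$. Hence $s_j$ is infinite, its entries lie in $G_\delta$, and each of them is an entry of a member of some $\bar t_{\nu\rest n}$. Moreover no $G_\gamma$ with $\gamma<\delta$ contains all the entries of $s_j$.

Since $s_j\in I_y$, it is admissible, with a ladder $\nu_j$ on some $\delta'\leq\delta$. Suppose that $\delta'<\delta$. The even entries of $s_j$ lie in $G_{\delta'}$, and its odd entries lie in finitely many cosets $z+G_{\delta'}$ with $z\in G_\delta$. So all its entries lie in one $G_\gamma$ with $\gamma<\delta$, a contradiction. Thus $\delta'=\delta$, and the shift of $s_j$ is $\emptyset$. It follows that $\nu_j\in B_\delta(y(\delta))$ and $\ran\nu_j\subseteq F[\nu]$, which is (C1).

Let $m<\omega$ and $i=\#(\nu_j,\nu(m))$. Then $s_j(2i)\notin G_{\nu(m)}$. So if $s_j$ is active at some $n<m$, the witness $k$ is less than $2i$. Hence $s_j$ is active at no more than $2i$ numbers below $m$. By Claim~\ref{cl:active}, there are only finitely many $n$ at which none of $s_1,\dots,s_r$ is active. If $K$ is their number, (C2) follows.
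\end{proof}

\begin{theorem}\label{thm:nonclass}
If $T'$ is non-classifiable, then $\EP\leq_c\iso{T'}$.
\end{theorem}

\begin{proof}
Suppose that $M(I_x)\cong M(I_y)$. Apply Lemma~\ref{lem:cover} in both directions. Let $F$ be the pointwise union of the two functions and $C$ the intersection of the two clubs. If $C'$ is the club given by Lemma~\ref{lem:ladders}, then $x(\delta)=y(\delta)$ for all $\delta\in C'\cap\So$. Together with Lemma~\ref{lem:iso}, this shows that
\[
x\mathrel{\EP}y\iff M(I_x)\cong M(I_y).
\]

It remains to code $M(I_x)$ continuously. Let $\langle(\tau_i,\bar s_i)\mid i<\kappa\rangle$ list the pairs for which $\tau_i(\bar s_i)$ is a single element of $M^*$. For each element of $M(I_x)$, take the least $i$ such that $\bar s_i$ is from $I_x$ and $\tau_i(\bar s_i)$ is that element. Let $Z_x$ be the set of these indices. Its increasing enumeration gives a copy of $M(I_x)$ with domain $\kappa$.

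Whether a sequence belongs to $I_x$ depends on at most one coordinate of $x$. So each proper initial segment of $Z_x$ is determined by a bounded part of $x$. The relations among the elements $\tau_i(\bar s_i)$ are those of $M^*$ and do not depend on $x$. Hence the code of the copy is a continuous function of $x$.
\end{proof}

\section{The Gap}

We can now prove the theorem stated in the introduction.

\begin{theorem}\label{thm:main}
If $T$ is classifiable and $T'$ is not, then $\iso{T}\leq_c\EP\leq_c\iso{T'}$ and $\EP\nleq_B\iso{T}$. In particular $H(\kappa)$ holds.
\end{theorem}

\begin{proof}
The reductions are Corollary~\ref{cor:class} and Theorem~\ref{thm:nonclass}. The $\Etwo$-class of the constant function $1$ does not have the property of Baire, so it is not Borel (\cite{HS}; see \cite[Lemma 1.11]{HKb}). Therefore every relation to which $\Etwo$ is Borel reducible has a class that is not Borel. This applies to $\EP$ and to $\iso{T'}$. All the classes of $\iso{T}$ are Borel by Corollary~\ref{cor:class}, so neither relation is Borel reducible to $\iso{T}$.
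\end{proof}

The same proof characterizes classifiability at every $\kappa$.

\begin{corollary}
The following are equivalent for a theory $T$.
\begin{enumerate}
\item $T$ is classifiable.
\item Every $\iso{T}$-class is Borel.
\item $\Etwo\nleq_B\iso{T}$. \qed
\end{enumerate}
\end{corollary}

We turn to the relations inside the gap. A set is $\Delta^1_1$ if both it and its complement are projections of Borel sets. Such sets are Borel$^*$ \cite{MV}, so the relations below belong to the class considered in \cite{HKM}. Let $E_0$ be eventual equality on $2^\kappa$. Kulikov \cite{Ku} embedded $\Pow(\kappa)$, ordered by inclusion modulo the non-stationary ideal on $\So$, into the Borel equivalence relations strictly below $E_0$. Splitting $\So$ into $\kappa$ stationary sets, we may state his result as follows.

\begin{theorem}[\cite{Ku}]\label{thm:Ku}
There are Borel equivalence relations $K_Y$ on $2^\kappa$, for $Y\subseteq\kappa$, such that $K_Y\leq_BE_0$, $E_0\nleq_BK_Y$, and $K_Y\leq_BK_{Y'}$ if and only if $Y\subseteq Y'$.
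\end{theorem}

\begin{theorem}
If $T$ is classifiable and $T'$ is not, then $(\Pow(\kappa),\subseteq)$ embeds into the $\Delta^1_1$ equivalence relations strictly between $\iso{T}$ and $\iso{T'}$, ordered by $\leq_B$.
\end{theorem}

\begin{proof}
Identify $\Pow(\kappa^{<\omega})$ with $2^\kappa$. For $p\subseteq\kappa^{<\omega}$, consider the game of length $\omega$ in which $\PI$ and $\PII$ alternately choose ordinals below $\kappa$, and $\PII$ wins if every position belongs to $p$. Let $P$ be the set of those $p$ for which she has a winning strategy.

\begin{claim}
$P$ is not Borel.
\end{claim}

\begin{proof}
For every Borel set $B\subseteq2^\kappa$ there are open sets $O_\rho$, $\rho\in\kappa^{<\omega}$, such that $\eta\in B\Leftrightarrow\{\rho\mid\eta\in O_\rho\}\in P$. This follows by induction on $B$. For a basic open set take $O_\rho=B$. For an intersection or a union, let $\PI$ or $\PII$, respectively, select one of the sets in the first round.

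Code all families of open sets $\langle O^\xi_\rho\rangle$ by elements $\xi\in2^\kappa$, so that $\eta\in O^\xi_\rho$ is an open condition on $(\xi,\eta)$. If $P$ were Borel, then $\{\eta\mid\{\rho\mid\eta\in O^\eta_\rho\}\notin P\}$ would be Borel. But no $\xi$ codes a family for this set.
\end{proof}

For an equivalence relation $K$ on $2^\kappa$, define $D(K)$ on $(2^\kappa)^3\cong2^\kappa$ by letting $(p,\eta,\xi)$ and $(p',\eta',\xi')$ be equivalent if
\[
(p,p'\in P\text{ and }\eta\mathrel{K}\eta')\quad\text{or}\quad(p=p'\notin P\text{ and }\xi\equiv\xi').
\]
Here $\equiv$ refers to the vocabulary of $T$. Both $P$ and $\equiv$ are defined by determined games, so they are $\Delta^1_1$. Hence $D(K)$ is $\Delta^1_1$ when $K$ is Borel. The classes of the first kind are not Borel, as they have $P$ as a section. The classes of the second kind are Borel, by the proof of Corollary~\ref{cor:class}.

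We first show that $K\leq_BK'$ if and only if $D(K)\leq_BD(K')$. A reduction of $K$ to $K'$ can simply be applied to the second coordinate. Conversely, a Borel reduction $f$ of $D(K)$ to $D(K')$ maps non-Borel classes into non-Borel classes. So for fixed $p\in P$ and $\xi$, the second coordinate of $f(p,\eta,\xi)$, as a function of $\eta$, reduces $K$ to $K'$.

Next, $\iso{T}\leq_B{\equiv}$ by Lemma~\ref{lem:class}: send all non-models of $T$ to one fixed non-model, and leave the models unchanged. Fixing some $p\notin P$ gives ${\equiv}\leq_cD(K)$. On the other hand $D(K)\nleq_B\iso{T}$, since $D(K)$ has a non-Borel class.

Finally we show that $D(E_0)\leq_c\EP$. To $(p,\eta,\xi)$ and a limit ordinal $\delta$ assign the following datum. If $\PII$ has a winning strategy in the game for $p$ with moves restricted to $\delta$, it is the class of $\eta\rest\delta$ modulo eventual equality. Otherwise it is the pair $(p\cap\delta^{<\omega},x_\xi(\delta))$, with $x_\xi$ from Lemma~\ref{lem:EF}. There are at most $2^{|\delta|}$ possible data, so we can code them by distinct subsets of $\delta$. This gives a continuous map into $\X$. For club many $\delta$, the first case occurs if and only if $p\in P$. Hence $D(E_0)$-equivalent triples have the same data on a club, and inequivalent triples have different data on a club.

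By Theorems~\ref{thm:nonclass} and~\ref{thm:Ku}, for every $Y\subseteq\kappa$ we have
\[
\iso{T}\leq_BD(K_Y)\leq_BD(E_0)\leq_c\iso{T'},
\]
and the first two inequalities are strict. So $Y\mapsto D(K_Y)$ is the required embedding.
\end{proof}

If $\kappa$ is not strongly inaccessible, then $|\Pow(\delta)|=\kappa$ for all large $\delta<\kappa$. In that case Theorem~\ref{thm:nonclass} also gives $\Ekap\leq_c\iso{T'}$ for every non-classifiable $T'$. Our proof does not give this in the remaining case.

\begin{question}
Let $\kappa$ be strongly inaccessible. Is $\Ekap\leq_B\iso{T'}$ for every non-classifiable theory $T'$?
\end{question}

\end{document}
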